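\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{step}{Step}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\N}{{\mathfrak N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\pa}{{\partial}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Algebraic approximation of submanifolds\dots]
{Algebraic approximation of submanifolds and maps with prescribed solitary points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A generic morphism from a real algebraic $d$-fold to a real $(c+d)$-fold $X$ sends a $(d-c)$-dimensional family of non-real points to real points of $X$. We show how to cancel these solitary points when $c\ge3$ is odd and $d\le c+1$. We then determine all pairs $(c,d)$ such that, for every smooth projective $X$, every $d$-dimensional submanifold of $X(\R)$ with algebraic bordism class can be approximated by nonsingular real algebraic sets. This is so exactly when $c=1$, or $d<c$, or $c+1$ is a power of $2$ and $d\le c+1$. The result settles all cases of this problem left open by Benoist.
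\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Let $X$ be a smooth projective variety over $\R$ of dimension $n=c+d$, $c\ge1$, and let $j\colon M\to X(\R)$ be the inclusion of a closed smooth submanifold of dimension $d$. We say that $M$ is {\em approximable} if every $C^\infty$-neighborhood of $j$ contains an embedding $\phi$ with $\phi(M)=Y(\R)$, where $Y\subset X$ is a closed subvariety which is smooth along $Y(\R)$.

A class in the unoriented bordism group $\N_d(X(\R))$ is {\em algebraic} if it is represented by $V(\R)\to X(\R)$ for some morphism $V\to X$ from a smooth projective $d$-fold. By resolution of singularities, an approximable submanifold has an algebraic bordism class. We call the pair $(c,d)$ {\em unobstructed} if the converse holds for all $X$ and $M$, and {\em obstructed} otherwise. Homology has $\Z_2$-coefficients unless others are indicated. We write $\cl_\R\colon CH_\ast(X)\to H_\ast(X(\R))$ for the Borel--Haefliger map \cite{BH}, $H^\alg_\ast$ for its image, and $\tau$ for complex conjugation.

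If the bordism class of $j$ is algebraic, then the relative Nash--Tognoli theorem \cite{AK1,BT} gives a morphism $g\colon V\to X$ whose restriction to $V(\R)$ is close to $j$. The difficulty is that $g(V)$ may have further real points, which come from the set
$$
\Sigma(g)=\bigl\{z\in V(\C)-V(\R)\colon g(z)\in X(\R)\bigr\}.
$$
The points of $g(\Sigma(g))$ are called {\em solitary}. The expected dimension of the semialgebraic set $\Sigma(g)$ is $d-c$. We say that a morphism $g$ from a smooth projective $d$-fold is {\em tame} if $\dim\Sigma(g)\le d-c$.

Let $\alpha(m)$ be the number of ones in the binary expansion of $m$. Benoist \cite[\S0.3]{Be} proved that $(c,d)$ is unobstructed if $d<c$ or $c=1$, and that it is obstructed if $d\ge c$ and $\alpha(c+1)=2$. He left the other values of $c$ open, and singled out $c=3$. We decide all the remaining pairs.

\begin{theo}\label{t1}
Let $c\ge2$.
\begin{itemize}
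\item[{\rm (a)}] If $c+1$ is a power of $2$, then $(c,c)$ and $(c,c+1)$ are unobstructed.
\item[{\rm (b)}] If $c+1$ is not a power of $2$ and $d\ge c$, then $(c,d)$ is obstructed.
\item[{\rm (c)}] If $d\ge c+2$, then $(c,d)$ is obstructed.
\end{itemize}
Consequently a pair $(c,d)$ with $c\ge 1$ is unobstructed if and only if $c=1$, or $d<c$, or $c+1$ is a power of $2$ and $d\le c+1$. For example, $(3,d)$ is unobstructed if and only if $d\le4$.
\end{theo}

Theorem \ref{t1} is proved in Subsection \ref{s:pairs}. The case $\alpha(c+1)=2$ of (b) is Benoist's theorem. The rest of (b) uses his double point congruence together with a divisibility theorem of Rees and Thomas \cite{RT}. The examples for (c) are detected in complex $K$-theory. The idea of obstructing approximation by means of the inclusion $X(\R)\subset X(\C)$ appears in \cite{AK2}, and Banecki \cite{Ba2} has used invariants of complexifications to disprove a related conjecture, with $(c,d)=(2,4)$. If $X(\R)$ is replaced by $\R^n$, then approximation is always possible \cite{Ba1}.

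Part (a) is deduced from a result on the solitary points of varieties without real points. Let $b\colon B\to X$ be a morphism from a smooth projective $d$-fold with $B(\R)=\emptyset$. Since $\tau$ acts freely on $B(\C)$, we can perturb $b$ to a smooth equivariant map $b'$ transverse to $X(\R)$. The closed manifold $b'^{-1}(X(\R))/\tau$ represents a class $s(b)\in H_{d-c}(X(\R))$, the {\em solitary class} of $b$. A class of the form $s(b)$ with $b$ tame is called {\em realizable}.

\begin{theo}\label{t2}
Let $X$ be a smooth projective real variety of dimension $c+d$.
\begin{itemize}
\item[{\rm (a)}] If $c+1$ is a power of $2$ and $d\ge c$, then every class in $H^\alg_{d-c}$ is realizable.
\item[{\rm (b)}] Let $c\ge3$ be odd and let $d=c$ or $d=c+1$. If every class in $H^\alg_{d-c}$ is realizable, then every $d$-dimensional closed submanifold of $X(\R)$ with algebraic bordism class is approximable.
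\end{itemize}
\end{theo}

Theorem \ref{t2} is proved in Subsections \ref{s:psc} and \ref{s:rsl}.

The plan of the proof is taken from the work of Ekholm, Sz\H ucs and Terpai \cite{EST} on cusps of smooth maps. They cancel cusps in pairs along arcs, and correct the number of cusps by adding a closed manifold. A divisibility property of a normal characteristic number then decides whether an obstruction remains. Here solitary points take the place of cusps, varieties without real points take the place of closed manifolds, and the theorem of Rees and Thomas takes the place of the theorem of Stong used in \cite{EST}. We also use residual intersections, in the spirit of \cite{Hi} and \cite{Be}, and a theorem of Koll\'ar and Voisin \cite{KV}.

\section{Cancelation of solitary points}\label{sec:2}
In this section $c\ge3$ is odd. Let $T$ be a smooth projective real variety of dimension at least $4$, with $T(\C)$ simply connected and $T(\R)$ non-empty and connected. Let $E$ be a vector bundle on $T$ of rank $r=\dim T+c$ with the following properties.
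\begin{itemize}
\item[(E1)] The sections of $E_\C$ have arbitrary $1$-jets at any five distinct points of $T(\C)$.
\item[(E2)] The class $c_1(E)-c_1(T)$ is odd on some $2$-sphere in $T(\C)$.
\end{itemize}

Let $\Gamma$ be the real vector space $H^0(T,E)$. A zero $z\in T(\C)$ of $s\in\Gamma$ is {\em simple} if $ds_z$ is injective. In that case every section close to $s$ has at most one zero near $z$. This zero is simple, and it is real if $z$ is real.

By (E1), having a real zero somewhere is a condition of codimension $c$ in $\Gamma$, and having a pair of conjugate non-real zeros is a condition of codimension $2c$. For the configurations used below these codimensions add, and asking that a zero be non-simple adds at least $c+1$. We use the following semialgebraic subsets of $\Gamma$.
\begin{itemize}
\item $\Gamma_0$ consists of the sections without zeros in $T(\C)$.
\item $\Delta$ consists of the sections whose only zeros are one pair of simple non-real zeros.
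\item $\Delta'$ consists of the sections which have a non-real zero and are not in $\Delta$. It has codimension at least $3c$.
\item $\Delta_\R$ consists of the sections with a real zero.
\end{itemize}
The set $\Gamma_1=\Gamma_0\cup\Delta$ is open, and $\Delta$ is a closed submanifold of $\Gamma_1$ of codimension $2c$. The fiber of its normal bundle $\nu$ at a section $s$ with zeros $z,\bar z$ is the cokernel of $ds_z$.

\begin{lemm}\label{l3}
Let $N$ be a compact manifold of dimension $2c$ or $2c+1$. Let $F\colon N\to\Gamma_1$ be a smooth map which is transverse to $\Delta$ and sends $\pa N$ into $\Gamma_0$. If $F^{-1}(\Delta)$ is null-homologous in $N$, then there is a smooth map $F'\colon N\to\Gamma_0$ which agrees with $F$ near $\pa N$.
\end{lemm}

\begin{remark}
For $\dim N=2c$ the lemma says that two points of $F^{-1}(\Delta)$ joined by an arc can be canceled. This is the counterpart of \cite[Lemma 3]{EST}. The Thom space in the proof is that of the intersection theory of Hatcher and Quinn \cite{HQ}.
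\end{remark}

\begin{proof}
By general position $\Gamma_0$ and $\Gamma_1$ are simply connected and the pair $(\Gamma_1,\Gamma_0)$ is $(2c-1)$-connected. We claim that
\begin{equation}\label{e:pi}
\pi_{2c}(\Gamma_1,\Gamma_0)\approx\Z_2,\qquad \pi_{2c+1}(\Gamma_1,\Gamma_0)=0,
\end{equation}
where the first group is generated by a normal disk of $\Delta$. This implies the lemma. Indeed, the primary obstruction to deforming $F$ into $\Gamma_0$ relative to a collar of $\pa N$ is the pull-back of the mod $2$ Thom class of $\nu$. It is Poincar\'e dual to $F^{-1}(\Delta)$, and there is no further obstruction.

Let $\Phi$ and $\Psi$ be the homotopy fibers of $\Gamma_0\to\Gamma_1$ and $\Delta\to\Gamma_1$. Write $\Gamma_1$ as the union of $\Gamma_0$ and a tubular neighborhood of $\Delta$, and pull this decomposition back to the contractible path space of $\Gamma_1$. This shows that the suspension of $\Phi$ is equivalent to the Thom space $\Theta$ of the pull-back of $\nu$ to $\Psi$. As $\Phi$ is $(2c-2)$-connected, Freudenthal's theorem gives $\pi_i(\Gamma_1,\Gamma_0)\approx\pi_i(\Theta)$ for $i\le2c+1$.

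We next study $\Psi$. The space $T'=(T(\C)-T(\R))/\tau$ has $\pi_1(T')\approx\Z_2$ and $\pi_2(T')\approx\pi_2(T(\C))$. The subspaces $A_z=\{s\in\Gamma\colon s(z)=0\}$ form a vector bundle over $T'$, and $\Delta$ is the complement in its total space of a closed set of codimension at least $c\ge3$. Hence $\Delta$ is connected, $\pi_1(\Delta)\approx\Z_2$, and $\pi_2(\Delta)\to\pi_2(T')$ is onto.

The group $\pi_2(\Gamma_1)\approx\pi_2(\Gamma-\Delta_\R)$ vanishes if $c>3$. Suppose that $c=3$. The sections with exactly one real zero, that zero being simple, form a submanifold whose complement in $\Delta_\R$ has codimension at least $2c$ in $\Gamma$. This submanifold is connected, since it is obtained from a vector bundle over $T(\R)$ by removing a set of codimension at least $c$. So $\pi_2(\Gamma_1)$ is generated by any one of its normal spheres. By (E1) there is a section $s$ whose zeros are three simple ones $z,\bar z,t$, with $t$ real, and $A_z$ is transverse to $\Delta_\R$ at $s$. A small normal sphere at $s$ inside $A_z$ lies in $\Delta$ and projects to a point of $T'$.

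Thus, for every $c$, the kernel of $\pi_2(\Delta)\to\pi_2(T')$ maps onto $\pi_2(\Gamma_1)$. By the homotopy sequence of $\Psi\to\Delta\to\Gamma_1$, the space $\Psi$ is connected, $\pi_1(\Psi)\approx\pi_1(T')\approx\Z_2$, and $\pi_2(\Psi)\to\pi_2(T')$ is onto.

Conjugation reverses the orientation of a complex vector space of odd dimension $c$, so $\nu$ is non-orientable over $\Psi$. With $\tilde\Z$ the corresponding local system, we get
$$
H_{2c}(\Theta;\Z)\approx H_0(\Z_2;\tilde\Z)\approx\Z_2,\qquad
H_{2c+1}(\Theta;\Z)\approx H_1(\Z_2;\tilde\Z)=0.
$$
Hence $\pi_{2c}(\Theta)\approx\Z_2$, and by Whitehead's exact sequence $\pi_{2c+1}(\Theta)$ is generated by the Hopf map $\eta$ on a fiber sphere. Stably $\nu$ is the pull-back of $E$ minus the tangent bundle of $T$. So (E2) gives a sphere in $\Psi$ on which $w_2(\nu)\ne0$. The Thom space over this sphere is $S^{2c}\cup_\eta e^{2c+2}$, and therefore $\eta$ vanishes in $\Theta$. This proves \eqref{e:pi}.
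\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{sec:3}
We begin with the two parts of Theorem \ref{t2}.

\subsection{Maps with prescribed solitary class}\label{s:psc}
A {\em flat datum} $(p;L_1,\dots,L_q)$ consists of a flat morphism $p\colon P\to X$ from a smooth projective variety $P$ of pure dimension, and line bundles $L_i$ on $P$. Koll\'ar and Voisin \cite{KV} proved that, over any field of characteristic $0$, the group $CH_\ast(X)$ is generated by the classes $p_\ast(c_1(L_1)\cdots c_1(L_q))$ of flat data.

\begin{lemm}\label{l4}
Let $(p;L_1,\dots,L_q)$ be a flat datum with $\dim P-q=d$, and let $A$ be a line bundle such that all $L_i\otimes A^2$ are very ample. Let $V\subset P$ be the common zero locus of general real sections of these bundles. Then $V$ is smooth and $p|V$ is tame.
\end{lemm}

\begin{proof}
Smoothness is Bertini's theorem. By flatness the set of non-real points of $P$ lying over $X(\R)$ has dimension at most $n+2(\dim P-n)$. The real sections of a very ample bundle take all complex values at a non-real point. So each such point imposes $2q$ independent linear conditions, and for general sections $\dim\Sigma(p|V)\le2\dim P-n-2q=d-c$.
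\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} (a)]
Realizable classes are closed under addition. It is therefore enough to realize $\cl_\R(\xi)$, where $\xi\in CH_{d-c}(X)=CH^{2c}(X)$ is the class of a flat datum $(p;L_1,\dots,L_q)$. Let
$$
Q=\{z_0^2+\dots+z_{c+1}^2=0\}\subset\PP^{c+1}.
$$
This quadric has dimension $c$ and no real points. (For $c=2^k-1$ it is a norm variety in the sense of Rost.) Apply Lemma \ref{l4} to the pull-back of the datum to $P\times Q$. We obtain a $d$-fold $B\subset P\times Q$ without real points and a tame morphism $b\colon B\to X$.

Put $Q'=Q(\C)/\tau$. By definition, $s(b)$ is obtained by intersecting the cycle $B(\C)/\tau\to(X\times Q)(\C)/\tau$ with the submanifold $X(\R)\times Q'$ and projecting to $X(\R)$. The homology class of this cycle is dual to the $\tau$-equivariant mod $2$ cycle class of the image of $[B]$ in $CH_\ast(X\times Q)$. Modulo $2$ the factors $A^2$ do not contribute, and this image is $\xi\times[Q]$.

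Let $\omega$ generate $H^1(B\Z_2)$, and view $\cl_\R(\xi)$ as a class in $H^{2c}(X(\R))$. By \cite[Theorem 1.18]{BW}, the equivariant class of $\xi$ restricts on $X(\R)$ to
$$
\sum_{i\ge0}Sq^i(\cl_\R\xi)\,\omega^{2c-i}.
$$
Integrating over the $2c$-manifold $Q'$, we find
$$
s(b)=\omega^{2c}[Q']\cdot\cl_\R(\xi).
$$
Now $Q'$ is the Grassmannian of $2$-planes in $\R^{c+2}$, and $\omega$ pulls back to $w_1$ of the tautological bundle. By Pieri's formula $\omega^{2c}[Q']$ is the Catalan number $\frac1{c+1}\binom{2c}{c}$ modulo $2$. This number is odd exactly when $c+1$ is a power of $2$.
\end{proof}

\begin{lemm}\label{l5}
Every algebraic class in $\N_d(X(\R))$ is represented by a tame morphism.
\end{lemm}

\begin{proof}
A flat datum defines a bordism class, that of the zero set of a transverse section of $L_1\oplus\dots\oplus L_q$ over $P(\R)$. These classes generate a subgroup $\mathcal G\subset\N_\ast(X(\R))$. The bundle $A^2$ is topologically trivial over $P(\R)$, so Lemma \ref{l4} shows that all elements of $\mathcal G$ of dimension $d$ are represented by tame morphisms. We show that $\mathcal G$ contains every algebraic class.

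Every element of $\N_\ast$ is the class of the real locus of a smooth projective variety, and we may multiply $P$ by such a variety. So $\mathcal G$ is an $\N_\ast$-submodule. By the theorem of Koll\'ar and Voisin it maps onto $H_\ast^\alg$. Choose homogeneous elements of $\mathcal G$ lifting a basis of $H_\ast^\alg$, and homogeneous bordism classes $h_i$ lifting a basis $\bar h_i$ of a complement of $H_\ast^\alg$. Together they form an $\N_\ast$-basis of $\N_\ast(X(\R))$, see \cite{CF}.

It remains to see that an algebraic class $[f\colon N\to X(\R)]=\sum a_ih_i$, $a_i\in\N_\ast$, is zero. Suppose not. Let $e$ be the least degree of a non-zero $a_i$, and let $w$ be a Stiefel--Whitney monomial of degree $e$ which is non-zero on that $a_i$. Then
$$
f_\ast\bigl(w(N)\cap[N]\bigr)=\sum_{\deg a_i=e}w[a_i]\,\bar h_i\notin H^\alg_\ast.
$$
The left hand side is a bordism invariant. It is algebraic, because the Stiefel--Whitney classes of a real locus are the images of Chern classes under $\cl_\R$. This is a contradiction.
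\end{proof}

\subsection{Removing the solitary locus}\label{s:rsl}
The next lemma is a form of the bordism argument of Tognoli, compare \cite{AK1,BT}.

\begin{lemm}\label{l6}
Let $g\colon V\to X$ be a morphism from a smooth projective $d$-fold such that $g|V(\R)$ is bordant to $j$. Then there exist
\begin{itemize}
\item a product $T$ of a projective space and a Grassmannian, with $\dim T\ge4$, and a vector bundle $E$ on $T$ of rank $\dim T+c$ satisfying {\rm (E2)},
\item a closed embedding $V\subset X\times T$ lifting $g$, and a smooth embedding $M\subset X(\R)\times T(\R)$ lifting $j$ and disjoint from $V(\R)$,
\item a smooth section $\sigma$ of $E$ over $X(\R)\times T(\R)$, transverse to the zero section, with zero set $M\sqcup V(\R)$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $K\to X(\R)$ be a smooth bordism with $\pa K=M\sqcup V(\R)$. For $a$ large, choose a closed embedding $V\subset\PP^{a-1}\subset\PP^a$ with $V(\R)\subset\R^{a-1}$, and extend the inclusion of $V(\R)$ to an embedding $K\subset\R^a$. Let $\nu_K$ be the normal bundle of $K$ in $X(\R)\times\R^a$. Its rank is $\rho=a+c-1$.

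Let $\mathcal N$ be the normal bundle of $V$ in $X\times\PP^{a-1}$. Over $V(\R)$ the bundles $\nu_K$ and $\mathcal N$ are stably isomorphic of the same rank $\rho>d$, hence isomorphic. The twist of $\mathcal N$ by the square of a sufficiently ample line bundle is globally generated. It is thus induced from the universal quotient bundle $\gamma$ by a morphism $V\to G$ to a Grassmannian of rank $\rho$ quotients. If $G$ is large enough, then $V(\R)\to G(\R)$ extends to a smooth map $K\to G(\R)$ inducing $\nu_K$.

Let $T=\PP^a\times G$, $E'=\gamma\oplus TG$ and $E=E'\oplus\OO$. The class $c_1(E)-c_1(T)$ has degree $1$ on a line in $G$, so (E2) holds. We now have embeddings $V\subset X\times T$ and $K\subset X(\R)\times T(\R)$, and the normal bundle of $K$ is isomorphic to $E'|K$.

Enlarge $K$ by an external collar and take a tubular neighborhood. Let $\sigma'$ be a section of $E'$ which is the tautological one on the tube. Let $u$ be a function on the enlarged manifold which is negative on the interior of $K$, positive outside $K$, and vanishes transversely along $\pa K$. On the tube put $h=u+|v|^2/\delta$, where $v$ is the normal coordinate. For small $\delta>0$ the set $\{h\le0\}$ is compact. Modify $h$ away from this set and extend it so that it is positive everywhere else. Then $\sigma=(\sigma',h)$ has the required zero set.
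\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} (b)]
Let $\mathcal U$ be an open neighborhood of $j$ consisting of embeddings. By Lemma \ref{l5} the bordism class of $j$ is represented by a tame morphism $V_0\to X$. Choose tame morphisms $b_i\colon B_i\to X$, $i=1,\dots,m$, with $B_i(\R)=\emptyset$, whose solitary classes span $H^\alg_{d-c}$. Apply Lemma \ref{l6} to
$$
V=V_0\sqcup B_1\sqcup\dots\sqcup B_m.
$$
A {\em base} will mean a union $V'$ of $V_0$ and some of the $B_i$. Let $U\subset X$ be an affine open set containing $X(\R)$. Let $\OO(1)$ be very ample on $T$, and let $q$ be a section of $\OO(2)$ without real zeros. The projection $X\times T\to X$ is denoted by $\pi$.

For large $l_0$, finitely many sections $t_i$ generate $\I_V\otimes E(2l_0)$ on $U\times T$. Since $V$ is smooth and $\sigma$ vanishes on $V(\R)$, we can write $\sigma=\sum f_it_i/q^{l_0}$ with smooth functions $f_i$. Approximate the $f_i$ in the $C^\infty$-topology by regular functions on $U\times(T-\{q=0\})$ and clear denominators. For every large $l$ this gives a section $F_0$ of $\I_V\otimes E(2l)$ on $U\times T$ with $F_0/q^l$ close to $\sigma$.

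We take $l$ so large that $E(2l)$ satisfies (E1) and that $\I_{V'}\otimes E(2l-1)$ is globally generated on $U\times T$ for each base $V'$. From now on we write $E$ for $E(2l)$, which still satisfies (E2), and use the notation of Section \ref{sec:2}. Sections of $E$ over $U\times T$ are the same as morphisms $U\to\Gamma$.

Fix a base $V'$. Let $s_1,\dots,s_e$ generate the $\OO(U)$-module of sections vanishing on $V'$. Let $D=\pi(V'(\C))\cap X(\R)$. This is a compact semialgebraic set, of dimension at most $d$ by tameness. The generators have two properties.
\begin{itemize}
\item[(S1)] If $x\in X(\R)-D$, then the vectors $s_i(x)$ span $\Gamma$.
\item[(S2)] If $x\in X(\R)$ and $z\in T(\C)-T(\R)$, then the $s_i$ span over $\R$ the fiber of $\I_{V'}\otimes E$ at $(x,z)$.
\end{itemize}
For (S1), multiply $\Gamma$ by a function which vanishes on $\pi(V')$ but not at $x$. For (S2), note that $\I_{V'}\otimes E(-1)$ is globally generated and that the real sections of $\OO(1)$ take all complex values at $z$. The fiber in (S2) is $E_z$ outside $V'$. On $V'$ it is $\Hom(N_{V'},E)$, where $N_{V'}$ is the normal bundle of $V'$ in $X\times T$. Both $N_{V'}$ and $E$ have rank $r$.

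A {\em $V'$-section} is an expression $F=\sum a_is_i$ with $a_i\in C^\infty(X(\R))$. It is {\em algebraic} if all $a_i$ lie in $\OO(U)$. We regard $F$ both as a map $X(\R)\to\Gamma$ and as a section of $E$ over $X(\R)\times T(\C)$. We call $F$ {\em good} if the following hold.
\begin{itemize}
\item[(i)] The map $\sum a_i\,ds_i\colon N_{V'}\to E$ is invertible at every point of $V'(\C)$ lying over $X(\R)$.
\item[(ii)] The real zeros of $F$ outside $V'$ form a transversely cut out manifold $M_F$, and there is a diffeomorphism $M\to M_F$ whose composition with $\pi$ lies in $\mathcal U$.
\end{itemize}
Goodness is an open condition on the coefficients $a_i$. The section $F_0$ satisfies (ii), and it satisfies (i) at real points.

Let $F$ be good, and let $R_F\subset X(\R)\times T(\C)$ be the set of its non-real zeros outside $V'$. Near a point of $V'$, condition (i) expresses $F$ as an invertible matrix times a system of local equations for $V'$. Near a point of $M_F$ all zeros of $F$ are real, because $\pi|M_F$ is an immersion and so the zeros in $M_F$ are simple. Both statements hold uniformly for coefficients close to the $a_i$. Hence $R_F$ is compact, and a small perturbation of $F$ moves it only within a small neighborhood of itself.

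\begin{step}\label{step1}
Let $F$ be an algebraic $V'$-section which satisfies {\rm (ii)}, and satisfies {\rm (i)} at real points. After adding a general small real linear combination of the $s_i$, the section $F$ is good and has the following properties. The set $S_F=\pi(R_F)$ is a closed $(d-c)$-manifold disjoint from $D\cup\pi(M_F)$. On the complement of $D\cup\pi(M_F)$ the map $F$ takes values in $\Gamma_1$ and is transverse to $\Delta$, and the preimage of $\Delta$ is $S_F$.
\end{step}

The non-real points of $V'$ over $X(\R)$ form a set of dimension at most $d-c\le1$. Singular complex matrices have real codimension $2$. So by (S2) condition (i) holds for a general combination. By (S2) again, a general combination has no point of $R_F$ over $D$, since
$$
\dim D+2\dim T-2r\le d-2c<0.
$$
By (S1), on $X(\R)-D$ it is transverse to $\Delta$, and it misses $\Delta'$ because $n\le2c+1<3c$. The step follows.

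\begin{step}\label{step2}
For $F$ as in Step \ref{step1}, the class $[S_F]$ lies in $H^\alg_{d-c}$. If $S_F$ is empty, then $\pi(M_F)$ is the real locus of a subvariety of $X$ which is smooth along it.
\end{step}

Let $W\subset U\times T$ be the closure of the part of the zero locus of $F$ outside $V'$. By (i), the points of $W(\C)$ over $X(\R)$ are those of $M_F\cup R_F$. The morphism $W\to U$ is proper. Its fiber over a point of $\pi(M_F)$ is one reduced real point, at which $W$ is smooth. Its fiber over a point of $S_F$ has two complex points.

The points of $U$ near which $W\to U$ fails to be a closed embedding form a Zariski closed set, and we have just seen that the real locus of this set is $S_F$. So $[S_F]$ is algebraic. If $S_F$ is empty, then the closure of $\pi(W)$ in $X$ is the required subvariety.

\begin{step}\label{step3}
For some base $V'$ there is a $V'$-section $F$ as in Step \ref{step1} with $[S_F]=0$ in $H_{d-c}(X(\R))$.
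\end{step}

Apply Step \ref{step1} to $F_0$ with the base $V$, and call the result $F_1$. By Step \ref{step2},
$$
[S_{F_1}]=\sum_{i\in J}s(b_i)
$$
for some $J\subset\{1,\dots,m\}$. Let $V'$ be obtained from $V$ by omitting the $B_i$ with $i\in J$. Then $F_1$ is also a good algebraic $V'$-section. Its set of non-real zeros outside the base now contains, in addition, the disjoint compact sets $\Sigma(b_i)$, $i\in J$. Let $F$ be a small perturbation of this $V'$-section as in Step \ref{step1}.

The class $[S_F]$ is computed from the transverse zero set $R_F/\tau$ in the manifold $X(\R)\times T'$, and so it is a sum of local contributions. The zeros near the old set $R_{F_1}$ contribute $[S_{F_1}]$. By (i), near $\Sigma(b_i)$ the section $F_1$ cuts out $B_i(\C)$ transversely in $U(\C)\times T(\C)$. So the zeros of $F$ near $\Sigma(b_i)$ represent the intersection of $B_i(\C)/\tau$ with $X(\R)\times T'$, which projects to $s(b_i)$. Hence
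$$
[S_F]=[S_{F_1}]+\sum_{i\in J}s(b_i)=0.
$$

We can now cancel the solitary points. Let $F$ be as in Step \ref{step3}. The manifold $S_F$ bounds a chain of dimension at most $2$. The set $D\cup\pi(M_F)$ has codimension at least $3$, so the chain can be chosen disjoint from it. Let $N\subset X(\R)-(D\cup\pi(M_F))$ be a compact submanifold of codimension $0$ which contains $S_F$ and the chain in its interior.

By Lemma \ref{l3} we can change $F$ in the interior of $N$ so that it maps $N$ into $\Gamma_0$. By (S1) this can be done by changing the coefficients $a_i$ in the interior of $N$. The new $V'$-section is good and has no non-real zeros outside $V'$. Both properties persist when we approximate its coefficients by elements of $\OO(U)$. The argument of Step \ref{step2} then gives a subvariety $Y\subset X$, smooth along $Y(\R)$, with $Y(\R)=\phi(M)$ for some $\phi\in\mathcal U$.
\end{proof}

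\subsection{Obstructed and unobstructed pairs}\label{s:pairs}

\begin{proof}[Proof of Theorem \ref{t1} (a)]
Here $c\ge3$ is odd, so the two parts of Theorem \ref{t2} apply.
\end{proof}

For the other parts we note that if $(c,d)$ is obstructed, then so is $(c,d+1)$. Indeed, if $M\subset X(\R)$ has algebraic bordism class, then so does $M\times\PP^1(\R)$ in $(X\times\PP^1)(\R)$. A close approximation $Y$ of the latter is transverse to $X\times\{0\}$ at its real points, and its fiber over $0$ approximates $M$.

We may also assume that an approximating subvariety has pure dimension $d$, by discarding its components without real points.

\begin{proof}[Proof of Theorem \ref{t1} (b)]
If $\alpha(c+1)=2$, this is \cite[Theorem 0.7]{Be}. Let $\alpha(c+1)\ge3$, so that $c\ge6$. It suffices to treat $d=c$. We use two known facts about a smooth projective real $c$-fold $W$.
\begin{itemize}
\item The number $\deg c_c(-TW)$ is divisible by $4$ when $\alpha(c+1)\ge3$, see \cite[Theorem 3]{RT}.
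\item Let $g\colon W\to X$ be a morphism to a smooth projective $2c$-fold which is a closed embedding over a neighborhood of $X(\R)$. Then
\begin{equation}\label{e:dp}
\deg\,(g_\ast[W])^2\equiv\deg c_c(g^\ast TX-TW)\pmod 4,
\end{equation}
see \cite[\S0.1 and \S4]{Be}. (The difference counts ordered double points. They occur in fours, since one can exchange the two points or conjugate them.)
\end{itemize}

Let $X=(\PP^1)^{2c}$, and consider the subvarieties $Z_1=(\PP^1)^c\times\{0\}$ and $Z_2=\{0\}\times(\PP^1)^c$. Their real loci cross in one point. Inside a ball around this point, join the two sheets by a tube, add a non-orientable $1$-handle, and create a second double point by a Whitney kink. The two double points can then be canceled by the Whitney trick. We obtain a submanifold $M\subset X(\R)$ which is bordant to $Z_1(\R)\sqcup Z_2(\R)$. In particular its bordism class is algebraic.

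Suppose that $Y$ is a close approximation of $M$, and let $g\colon W\to X$ be a resolution of $Y$ which is an isomorphism over the smooth locus. Then \eqref{e:dp} applies. Let $h_1,\dots,h_{2c}$ be the point classes of the factors of $X$, and write
$$
g_\ast[W]=\sum_{|I|=c}a_I\prod_{i\in I}h_i.
$$
Applying $\cl_\R$, we see that $a_I$ is odd for exactly two sets $I$, and that these are complementary. Hence the left hand side of \eqref{e:dp} is $2$ modulo $4$.

Since $c(TX)=\prod(1+2h_i)$, the right hand side is congruent modulo $4$ to
$$
\deg c_c(-TW)+2\sum_i\deg\bigl(g^\ast h_i\cdot c_{c-1}(-TW)\bigr).
$$
The first term is divisible by $4$. Modulo $2$, each degree in the sum is a Stiefel--Whitney number of the map $W(\R)\to X(\R)$ containing the factor $\overline w_{c-1}(W(\R))$. These numbers vanish, because the map is bordant to a union of two tori. So the right hand side of \eqref{e:dp} is $0$ modulo $4$, a contradiction.
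\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} (c)]
It suffices to treat $d=c+2$. Let $M$ be a closed submanifold of a closed manifold $N$, with normal bundle $\nu_M$. Restrict the $K$-theory Thom class of the complex bundle $\nu_M\otimes\C$ to the total space of $\nu_M$, and extend it by zero from a tubular neighborhood to $N$. This gives a class $\kappa(M)\in K^0(N)$, which is invariant under isotopy and multiplicative under products.

Let $Y\subset X$ be smooth along $Y(\R)$. A locally free resolution of $\OO_Y$ defines a class in $K^0(X(\C))$ with support in $Y(\C)$. Along the smooth locus it is the Thom class of the normal bundle \cite{AH}. Since $Y(\C)\cap X(\R)=Y(\R)$, its restriction to $X(\R)$ is $\kappa(Y(\R))$. Thus, if $M$ is approximable, then $\kappa(M)$ extends to $X(\C)$.

Now let
$$
X=(\PP^1)^4\times\PP^{2c-2},\qquad M=\R P^2\times\R P^{c}.
$$
Here $\R P^c\subset\R P^{2c-2}$ is linear, and $\R P^2$ is embedded in a ball in the torus $(\R P^1)^4$ with normal Euler number $\pm2$, see \cite{Ma}. The submanifold $M$ has dimension $c+2$ and codimension $c$. Its bordism class is algebraic, since the inclusion of $\R P^2$ is homotopic to a constant map.

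Let $\beta\in K^0((\R P^1)^4)$ be the class coming from a generator of $\tilde K^0(S^4)$ by collapsing the complement of the ball. The Chern character of $\kappa(\R P^2)$ is, up to sign, the normal Euler number times the top class. So $\kappa(\R P^2)=\pm2\beta$. If $\lambda$ is the complexified tautological line bundle on $\R P^{2c-2}$, then $\kappa(\R P^c)=(1-\lambda)^{c-2}$. Therefore
$$
\kappa(M)=\pm\beta\times2(1-\lambda)^{c-2}.
$$

For $c\ge3$ we have $2(1-\lambda)^{c-2}=2^{c-2}(1-\lambda)$. This is non-zero, because $1-\lambda$ has order $2^{c-1}$ in $K^0(\R P^{2c-2})$, see \cite{Ad}. For $c=2$ the second factor is $2$, which is also non-zero. As $\beta$ belongs to a basis of the free group $K^\ast((\R P^1)^4)$, the K\"unneth formula shows that $\kappa(M)\ne0$.

On the other hand, the inclusion $\R P^1\to\C P^1$ is null-homotopic. So every class which extends to $X(\C)$ is pulled back from $\R P^{2c-2}$, and is determined by its restriction to $\{x\}\times\R P^{2c-2}$. This restriction of $\kappa(M)$ is zero. Hence $\kappa(M)$ does not extend to $X(\C)$, and $M$ is not approximable.
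\end{proof}

The last assertion of Theorem \ref{t1} follows from (a)--(c) and the cases $d<c$ and $c=1$ proved in \cite{Be}.

\end{document}
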